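\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\das}{\dashrightarrow}
\newcommand{\wt}{\widetilde}
\newcommand{\setmin}{\smallsetminus}

\begin{document}

\title{Rounding and Weak Factorization of Birational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the weak factorization theorem in characteristic
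zero, including the statements on projectivity and on the open set left
untouched. Starting from a birational cobordism, we lower the largest order of
a finite stabilizer until the action is semi-free. The inductive step uses one
explicit graded algebra and one estimate of $2\times2$ determinants. It replaces
torification, toroidal factorization and $\pi$-desingularization.
\end{abstract}

\maketitle
\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}

The ground field $K$ is algebraically closed of characteristic zero, and $K^*$
is its multiplicative group. Varieties are irreducible and separated, and points
are closed.

\subsection{Statement of the main result}

We give a new proof of the following theorem, due to Abramovich, Karu, Matsuki
and W{\l}odarczyk \cite[Theorem 0.1.1]{AKMW} and to W{\l}odarczyk \cite{W3}.

\begin{theorem}[Weak Factorization]\label{Th:main}
Let $X_1$ and $X_2$ be complete nonsingular varieties over $K$. Let
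$\phi:X_1\das X_2$ be a birational map which identifies an open set
$U\subset X_1$ with an open subset of $X_2$. Then $\phi$ is the composite of
a chain of birational maps
\[
X_1=Z_0\stackrel{\varphi_1}{\das}Z_1\stackrel{\varphi_2}{\das}\cdots
\stackrel{\varphi_l}{\das}Z_l=X_2
\]
of complete nonsingular varieties, with the following properties.
\begin{enumerate}
\item Every $\varphi_i$ is an isomorphism on $U$.
\item For every $i$, one of $\varphi_i$, $\varphi_i^{-1}$ is the blowing up of a
nonsingular irreducible center which does not meet $U$.
\item For some $i_0$, the maps $Z_i\das X_1$ with $i\le i_0$ and the maps
$Z_i\das X_2$ with $i\ge i_0$ are projective morphisms.
\end{enumerate}
In particular, the $Z_i$ are projective whenever $X_1$ and $X_2$ are.
\end{theorem}

The proof also respects normal crossings boundaries and actions of finite
groups; see Section \ref{Sec:general}. We do not discuss algebraic spaces or
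complex manifolds, which are also treated in \cite{AKMW}. Nor do we address
strong factorization, for which see \cite{TZ} in dimension three.

\subsection{Earlier proofs}

The proofs known to us have two halves. The first is the theory of birational
cobordisms \cite{W2}, inspired by Morelli \cite{Morelli}. It expresses $\phi$ as
a sequence of wall crossings for a $K^*$-action on a nonsingular variety. When
all nonzero weights of the action are $\pm1$, each crossing is a blowing up
followed by a blowing down, and nothing more is needed. In general the quotients
have cyclic quotient singularities and the blowings up are weighted.

The second half removes the weights, and is the difficult one. In \cite{AKMW},
and later in \cite{AT}, the action is made toroidal by blowing up torific
ideals. The toroidal structures are then lifted to canonical resolutions, and
one applies the toroidal factorization theorem \cite{W1,Morelli,AMR}. In
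\cite{W3}, Morelli's $\pi$-desingularization algorithm is run on the local toric
models of the cobordism, and the resulting subdivisions are shown to patch
together. The streamlined version \cite{W4} of this argument is the simplest
earlier proof that we know.

We keep the first half and replace the second by Section \ref{Sec:rounding}.
No fans or toroidal embeddings occur, and the toric case of the theorem is not
assumed. Every construction is global, so no local choices have to be patched.
Resolution of singularities is needed only to produce the initial cobordism.

\subsection{Descent on the order of stabilizers}

Instead of a singular quotient $V/K^*$ we work with the nonsingular
$K^*$-variety $V$, which we call a \emph{level}. We allow two moves between
levels: crossing a wall, and blowing up a nonsingular invariant center. A
cobordism gives a chain of moves between two levels with free actions, whose
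quotients are the varieties to be compared. Let $r$ be the largest order of a
finite stabilizer in the chain. We show that if $r\ge2$, then there is another
chain with the same ends and smaller $r$.

The tool is the following operation on a $\ZZ$-graded algebra $A$, which we call
\emph{rounding}:
\[
\wt A=A_0\bigl[\,t,\ A_k\,t^{\lfloor k/r\rfloor}\ (k\in\ZZ)\,\bigr]
\ \subset\ A[t,t^{-1}].
\]
Applied to a level $V$, it produces a level $V^\dagger$ whose stabilizers have
order less than $r$. Applied to a wall with sides $W_-$ and $W_+$, it produces a
nonsingular variety with an action of $K^*\times K^*$. The quotients of this
variety are indexed by rays in a plane, and a line divides that plane into two
halves. One half contains $W_-$ and $W_+$. The other contains a path from
$(W_-)^\dagger$ to $(W_+)^\dagger$, along which all finite stabilizers have
order less than $r$.

\subsection{Relation with earlier work}

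Sections \ref{Sec:prelim} and \ref{Sec:cobordism} contain known material,
arranged for our purpose. The reduction to a projective morphism and the
construction of the cobordism follow \cite{W2,AKMW}. For cobordisms given by
extended Rees algebras see \cite{W6}. The variation of quotients comes from
\cite{BP,Thaddeus,DH} and was applied to factorization in \cite{HK,AKMW}. Lemma
\ref{Lem:flip} goes back to \cite{GS,Thaddeus}.

On quotients, the passage from $V$ to $V^\dagger$ is the weighted blowing up with
which Fujiki \cite{Fujiki} resolves cyclic quotient singularities. Stabilizers
on a single orbifold are also removed step by step in \cite{NP} and
\cite{Bergh}. An induction on determinants, which are the toric form of our
orders, already drives \cite{W1} and \cite{Morelli}. What we believe to be new
is the rounding of an entire wall, and the resulting fact that
$V\mapsto V^\dagger$ respects both kinds of moves (Propositions \ref{Prop:wall}
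and \ref{Prop:blowup}).

\subsection{Outline of the paper}

In Section \ref{Sec:prelim} we list the results quoted without proof, reduce to
the blowing up of an ideal, and treat semi-free actions. In Section
\ref{Sec:cobordism} we define the moves and construct a first chain. Section
\ref{Sec:rounding} is the inductive step. Theorem \ref{Th:main} is deduced in
Section \ref{Sec:proof} and refined in Section \ref{Sec:general}.

\section{Preliminaries}\label{Sec:prelim}

\subsection{Results quoted without proof}\label{Sec:quoted}

Besides elementary facts on quotients by tori, we use four theorems. For the
first two see \cite{Hironaka,BM,W5} and \cite[Theorems 3.35 and 3.36]{Kollar}.

\subsubsection*{Canonical resolution}
For every variety $W$ there is a sequence of blowings up $B\to W$ such that $B$
is nonsingular and $B\to W$ is an isomorphism over the nonsingular locus. The
sequence commutes with smooth morphisms, up to omitting empty centers. In
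particular, its centers are invariant under any algebraic group acting on $W$.

\subsubsection*{Canonical principalization}
A nonzero ideal $I$ on a nonsingular variety becomes the ideal of a divisor with
simple normal crossings support after a sequence of blowings up with nonsingular
centers lying over the zero set of $I$. The sequence commutes with smooth
morphisms in the same sense. If a simple normal crossings divisor is given, the
centers can be required to have normal crossings with its total transforms.

\subsubsection*{Chow's lemma}
Let $\Gamma\to X$ be a proper morphism of varieties which is an isomorphism over
a dense open set $U$. There is an ideal on $X$, trivial on $U$, whose blowing up
factors through $\Gamma$ \cite[Corollaire 5.7.12]{RG}.

\subsubsection*{Luna's fundamental lemma}
Let $\Spec A\to\Spec P$ be an equivariant morphism of nonsingular affine
$K^*$-varieties. Suppose that it is \'etale along a closed orbit $O$ and maps
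$O$ injectively onto a closed orbit. Then, after inverting an invariant function
which does not vanish on $O$, the map of invariants $P_0\to A_0$ is \'etale and
$A=A_0\otimes_{P_0}P$ \cite{Luna}.

\subsection{Reduction to the blowing up of an ideal}

In Theorem \ref{Th:main} we may enlarge $U$, so we assume that it is nonempty. A
morphism of varieties is projective if and only if it is proper and has a
relatively ample line bundle. Composites of such morphisms are projective.

\begin{lemma}\label{Lem:reduction}
There is a sequence $X\to X_1$ of blowings up, with nonsingular centers disjoint
from $U$, such that $X\das X_2$ is the blowing up of an ideal
$J\subset\cO_{X_2}$ which is trivial on $U$.
\end{lemma}

{\bf Proof.} Apply Chow's lemma to the closure of the graph of $\phi$, and
principalize the resulting ideal on $X_2$. This gives a sequence $X_2'\to X_2$
of blowings up, with nonsingular centers disjoint from $U$, such that
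$X_2'\das X_1$ is a morphism. In the same way we obtain $X\to X_1$ such that
$X\das X_2'$ is a morphism. The latter is projective because $X\to X_1$ is.
Hence $f:X\to X_2$ is projective.

Let $H$ be an $f$-ample divisor. Replacing it by $H-f^*f_*H$, we may assume that
it is exceptional. Since $X_2$ is normal, $J=f_*\cO_X(mH)$ is then an ideal, and
it is trivial on $U$. For sufficiently divisible $m>0$ we have
$J^k=f_*\cO_X(kmH)$ for all $k\geq0$, and so $X=\Bl_JX_2$. \qed

\subsection{Quotients and charts}

An action of $K^*$ on a variety $W$ is \emph{relatively affine} if there is an
invariant affine morphism $\pi:W\to Y$ to a variety. We always choose $Y$ to be
the quotient, so that
\[
W=\Spec_YA,\qquad A=\bigoplus_{k\in\ZZ}A_k,\qquad A_0=\cO_Y .
\]
By a \emph{function} we mean a local section of $A$. The stabilizer of a point is
the common kernel of the degrees of the homogeneous functions which do not vanish
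there. The same holds for any torus.

The \emph{sides} $W_+$ and $W_-$ are the open sets on which some homogeneous
function of positive, respectively negative, degree does not vanish. They have
no fixed points, and their quotients
$W_\pm/K^*=\Proj_Y\bigoplus_{k\ge0}A_{\pm k}$ are projective over $Y$.

Each fiber of $\pi$ contains a unique closed orbit. A closed invariant set which
misses that orbit can be removed by shrinking $Y$.

\begin{lemma}\label{Lem:charts}
Suppose that $W$ is nonsingular, and let $C\subset W$ be a nonsingular invariant
closed subscheme. Locally on $Y$ we have $A=A_0\otimes_{P_0}P$, where $A_0$ is
\'etale over $P_0$ and $P$ is a graded ring of one of two types, with
$\deg x_i=w_i$:
\begin{enumerate}
\item[(a)] $P=K[x_1,\dots,x_m]$, and every nonzero $|w_i|$ is the order of a
stabilizer in $W$;
\item[(b)] $P=K[y^{\pm1},x_1,\dots,x_m]$, where $d=\deg y>0$ is the order of a
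stabilizer in $W$, and $0\le w_i<d$.
\end{enumerate}
Moreover, $C$ is locally either empty or defined by some of the $x_i$.
\end{lemma}

{\bf Proof.} Take $Y$ affine, and let $O$ be the closed orbit in a given fiber,
with ideal $I$. Then $A/I$ is either $K$ or $K[y^{\pm1}]$, where $\deg y=d$ is
the order of the stabilizer. In the second case lift $y$ and $y^{-1}$ to
homogeneous functions and invert their product, so that $y$ is a unit.

Every graded $A/I$-module has a homogeneous basis. Lift such a basis of $I/I^2$
to homogeneous functions $x_i$. If $O\subset C$, choose them so that some of them
generate the ideal of $C$ near $O$. In the second case multiply them by powers
of $y$ to arrange $0\le w_i<d$. Luna's lemma now applies to $W\to\Spec P$, and
the claim about $C$ holds after shrinking $Y$.

Finally, in case (a) the fiber of $\pi$ through $O$ is isomorphic to the fiber of
$\Spec P\to\Spec P_0$ through the origin. The latter contains the $x_i$-axis if
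$w_i\neq0$, and the general point of that axis has stabilizer of order $|w_i|$.
\qed

\medskip
We call such a presentation a \emph{chart}, and we call $x_i$ and $y^{\pm1}$ its
\emph{coordinates}. Taking invariants and blowing up commute with the base change
$P_0\to A_0$, so they can be computed in $P$. The stabilizer of a point is
determined by the degrees of the coordinates which do not vanish there.

\subsection{Semi-free actions}

An action of $K^*$ is \emph{semi-free} if all its finite stabilizers are trivial.

\begin{lemma}\label{Lem:flip}
Let $N$ be a nonsingular variety with a relatively affine semi-free $K^*$-action,
and suppose that $N_+$ and $N_-$ are nonempty. Then the varieties
$Q_\pm=N_\pm/K^*$ and their closed subsets $C_\pm=(N_\pm\setmin N_\mp)/K^*$ are
nonsingular, and the birational map $Q_-\das Q_+$ lifts to an isomorphism
$\Bl_{C_-}Q_-\simeq\Bl_{C_+}Q_+$.
\end{lemma}

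{\bf Proof.} All claims can be checked in charts. In type (b) we have $d=1$ and
$N_+=N_-=N$, and they are clear. In type (a), write $u_i$, $v_j$, $s_h$ for the
coordinates of degrees $1$, $-1$, $0$. The first two kinds both occur, because
$N_+$ and $N_-$ are dense. On the open set $u_a\ne0$ of $Q_+$ we have coordinates
$u_i/u_a$ $(i\neq a)$, $u_av_j$, $s_h$, and $C_+$ is defined by the $u_av_j$.
Therefore $\Bl_{C_+}Q_+$ is covered by open sets with coordinates
\[
u_i/u_a\ \ (i\ne a),\qquad v_j/v_b\ \ (j\ne b),\qquad u_av_b,\qquad s_h .
\]
This description is symmetric in $u$ and $v$, so it also describes
$\Bl_{C_-}Q_-$. \qed

\section{Birational cobordisms}\label{Sec:cobordism}

From now on $S=X_2$, and $X=\Bl_JS$ is as in Lemma \ref{Lem:reduction}.

\subsection{Definitions}

\begin{definition}
A \emph{wall} is a nonsingular variety $W$ with a relatively affine $K^*$-action,
whose quotient is projective over $S$, together with an equivariant
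identification over $U$ of the inverse image of $U$ with $U\times K^*$. A
\emph{level} is a wall without fixed points. The \emph{order} of a wall is the
largest order of a finite stabilizer.
\end{definition}

We regard two walls as equal if the identity of $U\times K^*$ extends to an
isomorphism between them. The sides of a wall are levels. A level has only charts
of type (b), so it is equal to both of its sides. A \emph{chain of walls} joining
two levels is a sequence of levels between them in which any two consecutive
terms are the two sides of a wall.

\subsection{Variation of quotients}\label{Sec:variation}

Let $Y$ be a variety projective over $S$. Let $R=\bigoplus R_{k,n}$ be a finitely
generated $\ZZ^2$-graded $\cO_Y$-algebra with $R_{0,0}=\cO_Y$, such that
$M=\Spec_YR$ is a variety. The torus $T=K^*\times K^*$ acts on $M$. We write $G$
for its second factor, which corresponds to the degree $n$, and we identify $T/G$
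with $K^*$.

For $p\in M$, let $\sigma(p)\subset\QQ^2$ be the cone spanned by the degrees of
the homogeneous functions which do not vanish at $p$. It suffices to use a finite
set of local homogeneous generators of $R$. Hence these cones are polyhedral and
finite in number. For $0\ne\theta\in\QQ^2$ put
\[
M(\theta)=\{p\in M:\theta\in\sigma(p)\}.
\]
This is the union of the open sets $\{f\neq0\}$, where $f$ is homogeneous and
$\deg f\in\QQ_{>0}\theta$. Thus $M(\theta)$ is affine over its quotient by $T$,
which is
\[
Y(\theta)=\Proj_Y\bigoplus_{\alpha\in\QQ_{\ge0}\theta}R_\alpha
\]
and is projective over $Y$.

Call $\theta$ \emph{general} if it lies on none of the finitely many rays through
the degrees of the generators. As $\theta$ moves, $M(\theta)$ changes only at
those rays. If $\eta$ is linearly independent of $\theta$ and $\delta>0$ is small,
then
\begin{equation}\label{Eq:perturb}
M(\theta+\delta\eta)=\{p\in M(\theta):\ \sigma(p)\text{ meets }
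\QQ\theta+\QQ_{>0}\eta\}.
\end{equation}
Indeed, a polyhedral cone contains $\theta+\delta\eta$ for small $\delta>0$
exactly when it contains $\theta$ and meets this open half-plane. Throughout,
$\delta$ denotes a sufficiently small positive rational number.

Suppose that the second coordinate of $\theta$ is nonzero. We denote by
$M_\theta$ the quotient of $M(\theta)$ by $G$, glued from the spectra of the
rings $R[f^{-1}]^G$. The group $K^*$ acts on it relatively affinely, with
quotient $Y(\theta)$. Its homogeneous functions of degree $k$ are the fractions
$g/f^j$ of degree $(k,0)$. So \eqref{Eq:perturb}, with $\eta=(\pm1,0)$, gives
\begin{equation}\label{Eq:sides}
(M_\theta)_\pm=M_{\theta\pm(\delta,0)} .
\end{equation}

\begin{lemma}\label{Lem:segment}
Let $\theta$ and $\theta'$ be general, with second coordinates of the same
nonzero sign. Suppose that $M_\xi$ is a wall for every $\xi$ in the segment
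$[\theta,\theta']$. Then $M_\theta$ and $M_{\theta'}$ are levels, joined by a
chain of walls of the form $M_\xi$ with $\xi\in[\theta,\theta']$.
\end{lemma}

{\bf Proof.} If $\xi$ is general, then $M_\xi$ equals its sides by
\eqref{Eq:sides}, so it is a level. The segment has finitely many other points
$\xi$. By \eqref{Eq:sides} again, passing such a point replaces one side of
$M_\xi$ by the other. \qed

\begin{lemma}\label{Lem:sweep}
Let $W$ satisfy the definition of a wall, except that it may be singular. Let $B$
be nonsingular, and let $b:B\to W$ be a composite of blowings up of invariant
ideals which are trivial on $U\times K^*$. Then $b^{-1}(W_-)$ and $b^{-1}(W_+)$
are levels. They are joined by a chain of walls which are invariant open subsets
of $B$.
\end{lemma}

{\bf Proof.} Write $\pi:W=\Spec_YA\to Y$. A suitable product $L$ of powers of the
tautological bundles of the blowings up is $b$-ample and $K^*$-linearized. The
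algebra
\[
R=A\oplus\bigoplus_{n>0}\pi_*b_*L^{\otimes n}
\]
is finitely generated, and is bigraded by the weight and by $n$. We have
$B=\Proj_YR$ with respect to $n$. For $\theta$ in the upper half-plane,
$M_\theta$ is an invariant open subset of $B$.

Consider a point $p\in M$ at which some function with $n>0$ does not vanish, so
that $p$ defines a point of $B$. Its cone contains $(\pm1,0)$ if and only if its
image in $W$ lies in $W_\pm$. Over $U$ the cone contains both vectors, hence the
whole upper half-plane. So each of these $M_\theta$ contains $U\times K^*$ and is
a wall. By \eqref{Eq:perturb} we have $M_{(\pm1,\delta)}=b^{-1}(W_\pm)$. Now
apply Lemma \ref{Lem:segment}. \qed

\subsection{Moves}

A \emph{center} in a level $V$ is a nonsingular invariant closed subscheme $C$
disjoint from $U\times K^*$. It may be reducible or empty. By Lemma
\ref{Lem:sweep} with $W=V$, the blowing up $\Bl_CV$ is a level. Its order is at
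most that of $V$, since the stabilizer of a point is contained in the stabilizer
of its image.

\begin{definition}
We denote by $\sim_r$ the equivalence relation on levels of order at most $r$
generated by the following \emph{moves}:
\begin{enumerate}
\item[(W)] $W_-\sim_rW_+$, for a wall $W$ of order at most $r$;
\item[(B)] $V\sim_r\Bl_CV$, for a level $V$ of order at most $r$ and a center
$C\subset V$.
\end{enumerate}
\end{definition}

\subsection{Construction of a cobordism}

\begin{proposition}\label{Prop:cobordism}
There are levels $V_S$ and $V_X$ of order $1$, with quotients $S$ and $X$, such
that $V_S\sim_rV_X$ for some $r$.
\end{proposition}

{\bf Proof.} Put $J^k=\cO_S$ for $k\le0$, and let
\[
W=\Spec_S\bigoplus_{k\in\ZZ}J^kz^k,\qquad \deg z=1 .
\]
Over $U$ this is $U\times K^*$. The side $W_-$ is the open set $z^{-1}\ne0$,
which is $S\times K^*$. The side $W_+$ is covered by the open sets $fz\ne0$ with
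$f\in J$, on each of which there is a unit of degree $1$. It is therefore a
$K^*$-torsor over $\Proj\bigoplus_{k\ge0}J^k=X$.

Both sides are thus nonsingular, and the canonical resolution $B\to W$ is an
isomorphism over them. Take $V_S=W_-$ and $V_X=W_+$, and apply Lemma
\ref{Lem:sweep}. \qed

\section{Rounding}\label{Sec:rounding}

In this section we fix $r\ge2$. All walls and levels to which rounding is applied
have order at most $r$.

\subsection{Construction of the rounded algebra}

Let $W=\Spec_YA$ be a wall, and let $t$ be a new variable. For $f\in A_k$ put
\[
\wt f=f\,t^{\lfloor k/r\rfloor}.
\]

\begin{definition}
The \emph{rounding} of $A$ is the $\cO_Y$-subalgebra $\wt A\subset A[t^{\pm1}]$
generated by $t$ and all the $\wt f$. We grade it by $\deg(ft^n)=(k,n)$ for
$f\in A_k$, and we put $\wt W=\Spec_Y\wt A$.
\end{definition}

For homogeneous $f$ and $g$, the element $\wt{fg}$ is either $\wt f\,\wt g$ or
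$t\wt f\,\wt g$. So $\wt A$ is locally generated by $t$ and the roundings of any
set of homogeneous generators of $A$. In particular Section \ref{Sec:variation}
applies to $M=\wt W$.

In a chart, flatness of $A_0$ over $P_0$ gives $\wt A=A_0\otimes_{P_0}\wt P$.
There are three cases:
\begin{equation}\label{Eq:charts}
\wt P=\begin{cases}
K[t,\wt x_1,\dots,\wt x_m] & \text{in type (a), where } -r\le w_i\le r,\\
K[t,(yt)^{\pm1},x_1,\dots,x_m] & \text{in type (b) with } d=r,\\
P[t^{\pm1}] & \text{in type (b) with } d<r.
\end{cases}
\end{equation}
In the last case we used that the product of the roundings of $y$ and $y^{-1}$
is $t^{-1}$. This case applies over $U$, where $\wt W$ is therefore $U\times T$.

Define a linear form on $\QQ^2$ by
\[
\nu(k,n)=k-rn .
\]
On the degree of $\wt f$, for $f\in A_k$, its value is the remainder of $k$
modulo $r$. The next lemma is the only estimate in the inductive step for walls.

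\begin{lemma}\label{Lem:key}
The variety $\wt W$ is nonsingular, and $G$ acts semi-freely on it. If
$\sigma(p)$ meets the half-plane $\nu>0$ and the stabilizer of $p$ in $T$ is
finite, then this stabilizer has order less than $r$.
\end{lemma}

{\bf Proof.} Nonsingularity is clear from \eqref{Eq:charts}. In the third case of
\eqref{Eq:charts} the functions $y$ and $t$ are units of degrees $(d,0)$ and
$(0,1)$. So $G$ acts freely, and all stabilizers in $T$ have order at most $d<r$.

In the other two cases, the degree of each coordinate of $\wt P$ appears in the
list
\[
(0,1),\qquad \pm(r,1),\qquad (w,-1)\ \text{ with } -r<w<0,\qquad
(w,0)\ \text{ with } 0\le w<r .
\]
The second entries are $0$ or $\pm1$, so $G$ acts semi-freely.

Suppose that $\sigma(p)$ meets $\nu>0$. Then some coordinate which does not
vanish at $p$ has degree $\alpha$ with $\nu(\alpha)>0$. This means that
$\alpha=(w,0)$ or $\alpha=(w,-1)$, with $0<|w|<r$. If the stabilizer is finite,
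another coordinate which does not vanish at $p$ has degree $\beta$ linearly
independent of $\alpha$. The order of the stabilizer divides
$|\det(\alpha,\beta)|$, whose values are as follows:
\[
\begin{array}{c|cccc}
 & \beta=(0,1) & \beta=\pm(r,1) & \beta=(w',-1) & \beta=(w',0)\\ \hline
\alpha=(w,0) & w & w & w & 0\\
\alpha=(w,-1) & |w| & r-|w| & |w-w'| & w'
\end{array}
\]
In the entry $|w-w'|$, both $w$ and $w'$ lie strictly between $-r$ and $0$. So
every entry is less than $r$. \qed

\subsection{Rounding a level}\label{Sec:level}

Let $V=\Spec_YA$ be a level, and put
\[
V^\sharp=\Spec_Y\wt A^G .
\]
In a chart with $d<r$ we have $\wt P^G=P$. In a chart with $d=r$ we have
\begin{equation}\label{Eq:sharp}
\wt P^G=K[y^{-1},x_1,\dots,x_m],\qquad \deg y^{-1}=-r,\qquad 0\le w_i<r .
\end{equation}
Thus $V^\sharp$ is a wall, and $(V^\sharp)_-=V$.

\begin{definition}
We put $V^\dagger=(V^\sharp)_+$.
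\end{definition}

\begin{lemma}\label{Lem:dagger}
\begin{enumerate}
\item The level $V^\dagger$ has order less than $r$. If $V$ has order less than
$r$, then $V^\dagger=V$.
\item $V^\dagger$ is the quotient by $G$ of the open subset of $\wt V$ on which
some homogeneous function with $\nu>0$ does not vanish.
\end{enumerate}
\end{lemma}

{\bf Proof.} (1) In a chart with $d<r$ we have $V^\dagger=V^\sharp=V$, and the
stabilizers have order at most $d$. In the chart \eqref{Eq:sharp}, at each point
of $V^\dagger$ some $x_i$ with $0<w_i<r$ does not vanish.

(2) In every chart, $y^rt^d$ is a unit of $\wt A$ of degree $(rd,d)$, on which
$\nu$ vanishes. If $g$ is homogeneous of degree $\alpha$, then multiplying $g^d$
by a power of this unit gives a function of degree $(d\,\nu(\alpha),0)$ with the
same zeros as $g$. So the open set in question is the inverse image of
$(V^\sharp)_+$. \qed

\subsection{Rounding a wall crossing}

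\begin{proposition}\label{Prop:wall}
If $W$ is a wall of order at most $r$, then
$(W_-)^\dagger\sim_{r-1}(W_+)^\dagger$.
\end{proposition}

{\bf Proof.} Put $M=\wt W$ and $\theta_\pm=\pm(r,1)+(\delta,0)$. We move from
$\theta_-$ to $\theta_+$ inside the half-plane $\nu>0$.

\smallskip
STEP 1. \emph{We have $(W_\pm)^\dagger=M_{\theta_\pm}$.}
The side $W_+$ is covered by the open sets $\{f\ne0\}$ with $f\in A_{re}$ and
$e>0$. For such $f$, the rounding of $g/f^j$ is $\wt g/\wt f^{\,j}$. Hence the
rounding of $A[f^{-1}]$ is $\wt A[\wt f^{\,-1}]$. The elements $\wt f$ are
exactly the homogeneous functions on $M$ with degree in $\QQ_{>0}(r,1)$.
Therefore
\[
\wt{W_+}=M\bigl((r,1)\bigr).
\]
Inverting $\wt f$ does not change the values of $\nu$. So Lemma
\ref{Lem:dagger}(2) says that $(W_+)^\dagger$ is the quotient by $G$ of the set
of points of $M((r,1))$ whose cone meets $\nu>0$. By \eqref{Eq:perturb} this set
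is $M(\theta_+)$. The same argument with $e<0$ treats $W_-$.

\smallskip
STEP 2. \emph{We have $M_{\theta_\pm}\sim_{r-1}M_{(1,\pm\delta)}$.}
Let $\xi$ satisfy $\nu(\xi)>0$ and have nonzero second coordinate. Then $G$ has
no fixed points in $M(\xi)$, so by Lemma \ref{Lem:key} it acts freely there. It
follows that $M_\xi$ is nonsingular, and that its stabilizers are isomorphic to
the stabilizers in $T$ of the points of $M(\xi)$. Over $U$ it is
$(U\times T)/G=U\times K^*$. By Lemma \ref{Lem:key} again, $M_\xi$ is a wall of
order less than $r$. Now apply Lemma \ref{Lem:segment} to the segments
$[\theta_+,(1,\delta)]$ and $[\theta_-,(1,-\delta)]$.

\smallskip
STEP 3. \emph{We have $M_{(1,-\delta)}\sim_{r-1}M_{(1,\delta)}$.}
The group $G$ acts semi-freely on the nonsingular variety $N=M((1,0))$. The
action is relatively affine, because $N$ is affine over $Y((1,0))$. By
\eqref{Eq:perturb}, its sides are $N_\pm=M((1,\pm\delta))$. Lemma \ref{Lem:flip}
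shows that the levels $M_{(1,\pm\delta)}$ have a common blowing up, along the
nonsingular closed subsets $(N_\pm\setmin N_\mp)/G$. These are invariant because
$T$ preserves $N_\pm$. They miss $U\times K^*$ because $N_+$ and $N_-$ both
contain $U\times T$. We thus have two moves of type (B) between levels of order
less than $r$. \qed

\begin{example}
Take a chart with coordinates $x_1,x_2,x_3$ of degrees $-1,2,3$. This wall
describes the blowing up of a plane with weights $(2,3)$. Let $r=3$. The
functions $t,\wt x_1,\wt x_2,\wt x_3$ have degrees
\[
(0,1),\qquad(-1,-1),\qquad(2,0),\qquad(3,1).
\]
Between $\theta_-$ and $\theta_+$ we cross two of these rays. At $(-1,-1)$ we
find a wall with coordinates $t\wt x_1$, $\wt x_2$, $\wt x_1\wt x_3$ of degrees
$-1,2,2$. At $(2,0)$ we blow up a center of codimension two. The order has
dropped from $3$ to $2$.
\end{example}

\subsection{Rounding a blowing up}

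\begin{proposition}\label{Prop:blowup}
If $V$ is a level of order at most $r$ and $C\subset V$ is a center, then
$(\Bl_CV)^\dagger\sim_{r-1}V^\dagger$.
\end{proposition}

{\bf Proof.} Let $C^\sharp$ be the closure of $C$ in $V^\sharp$, and let
$b:B\to V^\sharp$ be its blowing up. Choose charts of $V$ adapted to $C$ as in
Lemma \ref{Lem:charts}.

If $d<r$, then $V^\sharp=V$ over the chart. There $C^\sharp$ is nonsingular, and
the stabilizers in $B$ have order at most $d$. If $d=r$ and $C$ is defined by the
$x_i$ with $i\in I$, then $C^\sharp$ is defined by the same coordinates in
\eqref{Eq:sharp}. So it is nonsingular, and $B$ is covered by open sets, indexed
by $a\in I$, with coordinates
\[
y^{-1},\qquad x_a,\qquad x_i/x_a\ \ (i\in I\setmin\{a\}),\qquad
x_j\ \ (j\notin I).
\]
Their degrees $-r$, $w_a$, $w_i-w_a$, $w_j$ all lie in $[-r,r]$. If $C$ is empty
over the chart, the same bound holds for the coordinates of \eqref{Eq:sharp}.
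Hence $B$ is nonsingular, and its finite stabilizers have order at most $r$.

By Lemma \ref{Lem:sweep}, the levels $b^{-1}(V)=\Bl_CV$ and
$V'=b^{-1}(V^\dagger)$ are joined by a chain of walls of order at most $r$.
Applying Proposition \ref{Prop:wall} to each of them, we get
$(\Bl_CV)^\dagger\sim_{r-1}(V')^\dagger$. But $V'$ is the blowing up of
$V^\dagger$ along the center $C^\sharp\cap V^\dagger$. So it has order less than
$r$, and $(V')^\dagger=V'\sim_{r-1}V^\dagger$. \qed

\begin{corollary}\label{Cor:descent}
If $V$ and $V'$ have order less than $r$ and $V\sim_rV'$, then $V\sim_{r-1}V'$.
\end{corollary}

{\bf Proof.} Apply $\dagger$ to every level in a sequence of moves from $V$ to
$V'$. The two ends do not change, by Lemma \ref{Lem:dagger}. Consecutive terms
become equivalent for $\sim_{r-1}$, by Propositions \ref{Prop:wall} and
\ref{Prop:blowup}. \qed

\section{A proof of the weak factorization theorem}\label{Sec:proof}

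\subsection{Moves of order one}

A level $V$ of order $1$ is a $K^*$-torsor over $V/K^*$. This quotient is
nonsingular and projective over $S$, and it contains $U$.

\begin{lemma}\label{Lem:one}
If $V\sim_1V'$, then $V/K^*\das V'/K^*$ is a composite of blowings up and down
with nonsingular centers disjoint from $U$. All the intermediate varieties are
nonsingular and projective over $S$.
\end{lemma}

{\bf Proof.} It is enough to treat one move. In a move (B), the center is the
inverse image of a nonsingular closed subscheme of $V/K^*$ disjoint from $U$, and
blowing up commutes with the flat morphism $V\to V/K^*$. In a move (W), the
action on the wall is semi-free and Lemma \ref{Lem:flip} applies. Its centers
miss $U$ because both sides contain $U\times K^*$. The common blowing up is
projective over $V/K^*$, hence over $S$. \qed

\subsection{Conclusion of the proof}

By Proposition \ref{Prop:cobordism} we have $V_X\sim_rV_S$ for some $r$, and both
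levels have order $1$. Repeated use of Corollary \ref{Cor:descent} gives
$V_X\sim_1V_S$. Lemma \ref{Lem:one} then factors $X\to S=X_2$ through nonsingular
varieties projective over $X_2$.

Place in front of this factorization the sequence of blowings up from $X_1$ to
$X$ given by Lemma \ref{Lem:reduction}. Its terms are projective over $X_1$, so we
may take $Z_{i_0}=X$. All the maps restrict to the identity of $U$, and so their
composite is $\phi$. Finally, omit the empty centers, and blow up each reducible
center one connected component at a time. This preserves the projectivity
statements, and Theorem \ref{Th:main} is proved. \qed

\section{Generalizations}\label{Sec:general}

\subsection{Normal crossings}

\begin{theorem}
In Theorem \ref{Th:main}, suppose that $X_1\setmin U$ and $X_2\setmin U$ are
simple normal crossings divisors. Then the factorization can be chosen so that
every $Z_i\setmin U$ is such a divisor, and every center has normal crossings
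with it.
\end{theorem}

{\bf Proof.} For a variety over $S$, call the inverse image of $S\setmin U$ its
\emph{boundary}. In Lemma \ref{Lem:reduction}, choose the centers over $X_1$ to
have normal crossings with the total transforms of $X_1\setmin U$. Then the
boundary of $X$ has simple normal crossings.

In Proposition \ref{Prop:cobordism}, follow the resolution by the canonical
principalization of the pullback of the ideal of $S\setmin U$. The boundary of
$B$ now has simple normal crossings. Since $W_-\to S$ and $W_+\to X$ are smooth,
the quotients of the two end levels become the canonical principalizations
$S'\to S$ and $X'\to X$ of the pullbacks of the same ideal. Locally on $S$ or
$X$, the equations of the boundary components define a smooth morphism to an
affine space, and the ideal is the pullback of a monomial ideal. By
functoriality, the centers of $S'\to S$ and $X'\to X$ are locally pulled back
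from torus-invariant centers. So they have normal crossings with the boundary,
and it remains to factor $X'\das S'$.

Call a move \emph{clean} if its wall or level has a simple normal crossings
boundary, and its center, if any, has normal crossings with that boundary. The
initial moves are clean, since their walls are open in $B$. For a clean move, we
can include equations of the boundary components through $O$ among the $x_i$ of
Lemma \ref{Lem:charts}. The boundary is then defined by a product
$\prod_{i\in E}x_i$. The boundary of $\wt W$ is defined by
$t\prod_{i\in E}\wt x_i$, and that of $V^\sharp$ in \eqref{Eq:sharp} by
$y^{-1}\prod_{i\in E}x_i$. Distinct factors define distinct components, so these
boundaries have simple normal crossings.

This property passes to open subsets and to quotients by free actions of $K^*$.
In such charts, the centers in Lemma \ref{Lem:flip} and Proposition
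\ref{Prop:blowup} are coordinate subspaces, and the boundaries are unions of
coordinate hyperplanes. Hence Propositions \ref{Prop:wall} and \ref{Prop:blowup}
turn clean moves into clean moves, and the centers in Lemma \ref{Lem:one} have
normal crossings with the boundary. \qed

\subsection{Group actions}

\begin{theorem}
In Theorem \ref{Th:main}, suppose that a finite group acts on $X_1$ and $X_2$,
commuting with $\phi$ and preserving $U$. If reducible centers are allowed, then
the factorization can be chosen equivariant.
\end{theorem}

{\bf Proof.} In Lemma \ref{Lem:reduction}, replace each ideal given by Chow's
lemma by the product of its translates, and replace $H$ by the sum of its
translates. Then $X\to X_1$ is equivariant and $J$ is invariant. The group acts
on the canonical resolution in Proposition \ref{Prop:cobordism} and on the line
bundle $L$ of Lemma \ref{Lem:sweep}, commuting with $K^*$. So it acts on the
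initial chain of walls. Every later variety and center is defined intrinsically
from that chain, since charts serve only to verify properties. Hence the group
acts on all of them. \qed

\end{document}
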